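# The non-amenable subgroups of Monod's group H(ℤ) and of Thompson's group F

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every subgroup of Thompson's group $F$, and every subgroup of Monod's group $H(\mathbb Z)$, is elementary amenable or contains a copy of $F$. This settles the Brin–Sapir conjecture for subgroups of $F$. Together with the non-amenability of $F$, it determines the non-amenable subgroups of $H(\mathbb Z)$: they are exactly those that are not elementary amenable.

## 1. Introduction

For $\Gamma\le \mathrm{PSL}_2(\mathbb R)$, let $G[\Gamma]$ be the group of homeomorphisms of the projective line $\mathbb P^1$ that are piecewise in $\Gamma$, with finitely many pieces. Let $H[\Gamma]$ be the stabilizer of $\infty$. For a subring $A\subseteq\mathbb R$, Monod's group $H(A)$ consists of the elements of $H[\mathrm{PSL}_2(A)]$ whose breakpoints are fixed points of hyperbolic elements of $\mathrm{PSL}_2(A)$.

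The *elementary amenable* groups form the smallest class that contains the finite and abelian groups and is closed under subgroups, quotients, extensions and directed unions. They are amenable.

### Previous results

Monod [13] proved that $H(A)$ is non-amenable for $A\ne\mathbb Z$, although it has no non-abelian free subgroup. Lodha and Moore [11] found a finitely presented non-amenable subgroup of $H(\mathbb R)$. In 2026, OpenAI [14] proved that $F$ is non-amenable; see [9, 10] for expositions. Since $H(\mathbb Z)$ contains $F$ [16], it follows that every $H(A)$ is non-amenable.

This leaves open which subgroups are non-amenable, even inside $F$. Brin and Sapir conjectured that every subgroup of $F$ is elementary amenable or contains $F$ (see [5] and [15, Problem 6.2]). Brin's ubiquity theorem [4] gives a sufficient condition for containing $F$. On the other side, Bleak, Brin and Moore [1] constructed finitely generated elementary amenable subgroups of $F$ of class $\alpha+2$ for every ordinal $\alpha<\varepsilon_0$.

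### New results

Let $\mathrm{PL}_+$ be the group of increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many pieces. For an integer $\lambda\ge2$, let $P_\lambda\le\mathrm{PL}_+$ consist of the maps with rational breakpoints and slopes in $\lambda^{\mathbb Z}$. Thus $F\le P_2$.

**Theorem A.** *Every subgroup of $P_\lambda$ is elementary amenable or contains a copy of $F$.*

**Theorem B.** *Let $\Gamma$ be $\mathrm{PSL}_2(\mathbb Z)$, or any non-uniform lattice in $\mathrm{PSL}_2(\mathbb R)$. For a subgroup $K\le H[\Gamma]$, the following are equivalent:*

1. *$K$ is non-amenable;*
2. *$K$ is not elementary amenable;*
3. *$K$ contains a copy of $F$.*

*The same holds for $K\le G[\Gamma]$ if condition 3 is replaced by "$K$ contains $F$ or a non-abelian free group".*

In particular, a subgroup of $H(\mathbb R)$ is non-amenable as soon as its intersection with $H(\mathbb Z)$ is not elementary amenable. This includes Monod's theorem, because $H(A)\supseteq H(\mathbb Z)$. For subgroups of $H(\mathbb Z)$ the criterion is best possible.

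We do not classify all subgroups of $H(A)$ for dense $A$. Nor do we prove the version of the Brin–Sapir conjecture for all of $\mathrm{PL}_+$, which is stated in [1].

Theorem A uses Brin's ubiquity theorem and is independent of the non-amenability of $F$. Three ideas in the proof have precedents: displacing supports to kill commutators [6], counting orbits of breakpoints [2], and the tree-like geometry of orbit graphs in Thompson's groups [3, 8]. We prove the versions that we need.

## 2. Reduction to two propositions

The *support* of a group or element is the set of points it moves. Its *orbitals* are the components of its support. Every orbit in an orbital accumulates at both ends. We write $K'$ for the commutator subgroup of $K$.

**Ubiquity theorem** (Brin [4]). *Suppose that $K\le\mathrm{PL}_+$ has an orbital $J$, and an element whose restriction to $J$ is the identity near exactly one end of $J$. Then $K$ contains a copy of $F$.*

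A *configuration* is a strictly increasing sequence $x=(x(0),x(1),\dots)$ in $[0,1]$. Put
$$\theta(x)=\sup_n x(n),\qquad x|_n=(x(0),\dots,x(n)).$$
We call $x|_n$ a *truncation*. Configurations carry the metric
$$\delta(x,y)=2^{-\min\{n\,:\,x(n)\ne y(n)\}}\qquad(x\neq y).$$
The group $\mathrm{PL}_+$ acts coordinatewise, by isometries. A compact set of configurations has only finitely many truncations of each length.

A *rigid space* for $G\le\mathrm{PL}_+$ is a $G$-invariant set $\mathcal X$ of configurations such that:

* **(R1)** For each $n$, the group $G$ is transitive on $\{x|_n:x\in\mathcal X\}$.
* **(R2)** If $x\in\mathcal X$ and $g\in G$ is the identity on a left neighbourhood of $\theta(x)$, then $gx=x$.

Generating sets $S$ are always finite and symmetric, and contain $1$. An *$S$-path* is a sequence with $x_{i+1}\in Sx_i$. A set is *$S$-connected* if any two of its points are joined by an $S$-path inside it.

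**Proposition 1.** *Suppose that a subgroup of $\mathrm{PL}_+$ is not elementary amenable and contains no copy of $F$. Then it has a finitely generated subgroup $G=\langle S\rangle$ with a rigid space in which some compact set contains an infinite $S$-connected set.*

**Proposition 2.** *Let $G=\langle S\rangle\le P_\lambda$. In a rigid space for $G$, no compact set contains an infinite $S$-connected set.*

Theorem A follows at once from these two statements.

## 3. Proof of Proposition 1

A group that is not elementary amenable has a finitely generated subgroup that is not elementary amenable. Its commutator subgroup is not elementary amenable either. We can therefore choose non-trivial finitely generated subgroups
$$G=G_0\ge G_1\ge G_2\ge\cdots,\qquad G_{n+1}\le G_n'.$$

One-sided slopes at a fixed point of $G_n$ are homomorphisms to an abelian group. Hence every element of $G_n'$ is the identity near each such point, and
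$$\overline{\operatorname{supp}G_{n+1}}\subseteq\operatorname{supp}G_n. \tag{1}$$
The numbers $a_n=\inf\operatorname{supp}G_n$ thus increase strictly to a limit $\tau$. By (1), $\tau$ lies in the support of every $G_n$. Let $I_n$ be the orbital of $G_n$ containing $\tau$. These intervals are nested, and $\inf I_n\ge a_n$.

**Lemma 3.** *For each $l$ there is $n\ge l$ such that $I_n\subseteq G_lI_m$ for all $m\ge l$.*

*Proof.* The sets $O_m=G_lI_m$, for $m\ge l$, are open, $G_l$-invariant and decreasing. Let $O$ be their intersection. We must show that $O$ contains some $I_n$.

The breakpoints of elements of $G_l$ lie in finitely many $G_l$-orbits, namely those of the breakpoints of the generators. So there is $j\ge l$ such that no element of $G_l$ has a breakpoint in $O_j\setminus O$.

If $I_{j+1}\subseteq O$, we are done. Otherwise choose $g\in G_{j+1}$ moving a point of $I_{j+1}\setminus O$. Among the finitely many orbitals of $g$ in $I_j$, take the leftmost one that is not contained in $O$, and let $c$ be its left endpoint. Then $c\in I_j$ by (1). Also $c\notin O_m$ for large $m$, since the complement of $O_m$ is closed and $g$-invariant.

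It follows that $g$ is affine near $c$, with slope different from $1$. So $c$ is the right endpoint of another orbital of $g$ in $I_j$, and by our choice that orbital lies in $O$. Consequently there is $n\geq l$ such that, for every $m\ge n$, the set $O_m$ has a component $V_m=(c_m,c)$.

Suppose that $c_m\in V_n$ for some $m>n$. Then $c_m\in hI_n\subseteq V_n$ for some $h\in G_l$, so some $k\in hG_nh^{-1}$ moves $c_m$. But $k$ preserves $hI_n$, and hence preserves $V_n$. It therefore fixes $c$, preserves $V_m$, and fixes $c_m$. This is a contradiction.

Thus $V_n\subseteq O$. Since $V_n$ contains a $G_l$-translate of $I_n$, we get $I_n\subseteq O$. ∎

Let $\widehat G$ be the set of maps $\psi:[0,\tau)\to[0,1]$ that agree with some element of $G$ on each interval $[0,p]$ with $p<\tau$. Let $W\subseteq\widehat G$ consist of the maps that are the identity near $\tau$. Then $W$ is a group of homeomorphisms of $[0,\tau)$.

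**Lemma 4.** *The fixed points of $W$ accumulate at $\tau$.*

*Proof.* Suppose not, and let $\alpha<\tau$ be the largest fixed point. Every $W$-orbit in $(\alpha,\tau)$ accumulates at $\tau$.

The group $W'$ also has no fixed point in $(\alpha,\tau)$. Indeed, if $W'$ fixed such a point $t$, then the stabilizer of $t$ would be normal, so all points of $Wt$ would have the same stabilizer. Every element of $W$ fixes the points of $Wt$ close to $\tau$. Thus $W$ would fix $t$.

Choose $l$ with $a_l>\alpha$, and take $n$ from Lemma 3. There is $w\in W'$ with $w(a_l)\in I_n$. The orbital $(a,b)$ of $w$ containing $a_l$ satisfies
$$a<a_l,\qquad b\in I_n,\qquad b<\tau.$$
Write $w=\prod_i[u_i,v_i]$ with $u_i,v_i\in W$. Choose $m\ge l$ such that all $u_i,v_i$ are the identity on $[a_m,\tau)$. In particular, $b\le a_m$.

We claim that some $k\in G$ agrees with $w$ on $[0,a_m]$ and is the identity on $I_m$.

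Choose $p\in I_m$ with $p<\tau$, and choose $\tilde u_i,\tilde v_i\in G$ agreeing with $u_i,v_i$ on $[0,p]$. Let $K$ be generated by these elements and $G_m$, and let $J$ be its orbital containing $I_m$. The intervals $J$ and $I_m$ have the same left endpoint, near which all $\tilde u_i|_J$ and $\tilde v_i|_J$ are the identity. By the ubiquity theorem, they are also the identity near the right end of $J$. So their supports in $J$ lie in a compact interval $Y\subset J$.

The group $K$ preserves $[0,a_m]$. Let $N$ be the kernel of its action there, so that $G_m\le N$. The fixed set of $N$ in $J$ is $K$-invariant and misses $I_m$. Every $K$-orbit in $J$ meets $I_m$, so this fixed set is empty. Hence some $\nu\in N$ satisfies $\nu Y\cap Y=\varnothing$. The element
$$k=\prod_i[\tilde u_i,\nu\tilde v_i\nu^{-1}]$$
proves the claim.

By Lemma 3, there is $h\in G_l$ with $h(b)\in I_m$. Since $h(a)=a$, the element $hkh^{-1}$ has orbital $(a,h(b))$. The element $k$ fixes both endpoints, so this interval is an orbital of $\langle k,hkh^{-1}\rangle$. On it, $k$ is the identity near $h(b)$ but not near $a$. The ubiquity theorem gives a copy of $F$, a contradiction. ∎

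Choose a configuration $q$ consisting of fixed points of $W$, with $\theta(q)=\tau$. Put
$$\mathcal X=\{\psi q:\psi\in\widehat G\}.$$
This set is $G$-invariant and satisfies (R1). If $g\in G$ is the identity on a left neighbourhood of $\theta(\psi q)$, then $g$ preserves the image $[0,\theta(\psi q))$ of $\psi$, and $\psi^{-1}g\psi\in W$. This proves (R2).

Choose generating sets $S_n$ of $G_n$, and put $S=S_0$. Choose balls $B_n=S_n^{r_n}$, with $r_n\ge1$, that contain $S_{n+1}$. Since $G_n$ is the identity on $[0,a_n]$, the formula
$$(b_n)\longmapsto\lim_n b_0b_1\cdots b_nq$$
defines a continuous map $\prod_nB_n\to\mathcal X$. Its compact image contains
$$X=\bigcup_nB_0B_1\cdots B_nq.$$

By downward induction on $j$, the set $B_j\cdots B_nq$ is $S_j$-connected. Indeed, each $B_jx$ is $S_j$-connected and contains $S_{j+1}x$. Therefore $X$ is $S$-connected.

Finally, some $s_n\in S_n$ moves $\tau$. The points $s_nq\in X$ differ from $q$ and converge to $q$. So $X$ is infinite, and Proposition 1 is proved. ∎

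## 4. A compactness lemma

For a relation $\mathcal E$, write $\mathcal E(x)$ for the set of points related to $x$. Call a reflexive relation on a compact metric space *stable* if every $\mathcal E(x)$ is finite and, for each $x$ and all $x'$ sufficiently close to $x$,
$$\delta(y',\mathcal E(x))\le\delta(x',x)\qquad\text{for all }y'\in\mathcal E(x').$$
Composites of stable relations are stable. So are restrictions to closed subsets, because the finitely many discarded neighbours of a point have positive distance from the subset.

For a stable relation and a non-empty finite set $C$, there is $\varepsilon>0$ such that
$$\delta(x',C)<\varepsilon,\quad y'\in\mathcal E(x')\quad\Longrightarrow\quad\delta(y',\mathcal E(C))\le\delta(x',C). \tag{2}$$

We regard a symmetric stable relation as a locally finite graph. A *ray* is an injective infinite path. A non-empty compact set is *$\mathcal E$-live* if all components of the graph induced on it are infinite. By König's lemma, each point of such a set starts a geodesic ray in the induced graph.

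**Lemma 5.** *Let $\mathcal E$ be symmetric and stable.*

(a) *If all components are finite, then the relation of lying in the same component is stable.*

(b) *The set of accumulation points of a ray is $\mathcal E$-live.*

(c) *Every $\mathcal E$-live set contains a minimal one.*

*Proof.* (a) Apply (2) repeatedly to a component $C$, for which $\mathcal E(C)=C$.

(b) Let $\Omega$ be the accumulation set of a ray $(x_i)$. Suppose that the graph induced on $\Omega$ has a finite component $C$. The finite set $\mathcal E(C)\setminus C$ misses $\Omega$. We can thus choose $\varepsilon$ in (2), and an index $i_0$, so that $x_i$ is at distance at least $\varepsilon$ from this set for all $i\ge i_0$.

If $i>i_0$ and $\delta(x_i,C)<\varepsilon$, then (2) gives $\delta(x_{i-1},C)\le\delta(x_i,C)$. Since $\liminf_i\delta(x_i,C)=0$, iterating backwards shows that $x_i\in C$ for all $i\ge i_0$. This contradicts injectivity.

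(c) By Zorn's lemma, it suffices to show that the intersection of a chain of live sets is live. It is non-empty and compact. If it had a finite component $C$, then some member of the chain would miss the finite set $\mathcal E(C)\setminus C$. That member would have $C$ as a component. ∎

## 5. Proof of Proposition 2

Fix $G=\langle S\rangle\le P_\lambda$ and a rigid space $\mathcal X$. Put
$$d(x,y)=\min\{r:y\in S^rx\},$$
with value $\infty$ between different orbits. Topological terms always refer to $\delta$.

For a locally constant function $\chi$ and an integer $r\geq 1$, the relation
$$y\in S^rx\quad\text{and}\quad\chi(y)=\chi(x) \tag{3}$$
is stable on every compact $K\subseteq\mathcal X$. Indeed, each $t\in S^r$ is an isometry, and the set of $x\in K$ with $tx\in K$ and $\chi(tx)=\chi(x)$ is closed.

The word *live*, without a prefix, refers to the relation $y\in Sx$. If $L$ is live, then so is $S^rL$.

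Suppose that Proposition 2 fails. By König's lemma and Lemma 5(b), a live set exists. We shall derive a contradiction to Lemma 7(c) below.

### 5.1. Heights and records

Choose integers $E,Q\ge1$ such that all breakpoints of elements of $S$ lie in $Q^{-1}\mathbb Z$, and all their pieces have the form $t\mapsto\lambda^kt+c$ with $|k|\le E$ and $c\in Q^{-1}\mathbb Z$.

Using left derivatives, define the *height of $gx$ above $x$* by
$$h(x,gx)=\log_\lambda g'_-(\theta(x))\in\mathbb Z.$$
This is well defined, since a piecewise linear map fixing $x$ is the identity on a left neighbourhood of $\theta(x)$. Within an orbit,
$$h(x,z)=h(x,y)+h(y,z),\qquad |h(x,y)|\le E\,d(x,y).$$

For an integer $R\ge0$, put $N=Q\lambda^R$, and let $\operatorname{cell}_R(x)$ be the interval $(j/N,(j+1)/N]$, with $j\in\mathbb Z$, that contains $\theta(x)$. Write $x\succeq_Ry$ if some $S$-path from $x$ to $y$ has all its vertices at height at most $R$ above $x$.

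**Lemma 6.** *Fix $R\geq0$. Let $g=s_r\cdots s_1$ with $s_i\in S$, and suppose that $h(x,s_i\cdots s_1x)\le R$ for all $i$. Then $g$ is affine on $\operatorname{cell}_R(x)$. If also $h(x,gx)\ge-R$, then this cell and the restriction of $g$ to it range over a finite set, independent of $x$ and $g$.*

*Consequently there is an integer $\rho(R)\ge1$ such that*
$$x\succeq_Ry,\quad h(x,y)\ge-R\quad\Longrightarrow\quad d(x,y)\le\rho(R). \tag{4}$$

*Proof.* We show by induction on $r$ that, on the cell,
$$g(t)=\lambda^e(t+b),\qquad e=h(x,gx),\quad b\in N^{-1}\mathbb Z.$$
Since $e\le R$, the preimage of $Q^{-1}\mathbb Z$ under this affine map lies in $N^{-1}\mathbb Z$. So the next generator is given by a single formula $t\mapsto\lambda^kt+c$ on the image of the cell. The composite is
$$t\longmapsto\lambda^{e+k}(t+b+\lambda^{-e-k}c).$$
It has the required form because $e+k\le R$.

If $|e|\le R$, then $b$ is bounded, since $g$ preserves $[0,1]$. This proves the finiteness assertion.

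For each of the finitely many restrictions that occur, choose one element $\bar g\in G$ with that restriction. By (R2), $gx=\bar gx$. Any bound $\rho(R)$ on the lengths of these elements gives (4). ∎

Put $D=\rho(E)$. A *record* of a path is a vertex strictly higher than all earlier vertices. The initial vertex counts as a record.

**Lemma 7.** *Let $(x_i)_{i\geq0}$ be an $S$-path in a compact set, with infinitely many distinct vertices.*

(a) *It has infinitely many records $u_0,u_1,\dots$, and*
$$u_j\succeq_0x_0,\qquad h(x_0,u_j)\ge j,\qquad d(u_j,u_{j+1})\le D.$$

(b) *Let $L$ be live. If $R\ge E$ and $x\succeq_Ry$ for some $y\in L$, then $x\in S^{\rho(R)}L$. In particular, if $x_0\in GL$, then $u_j\in S^DL$ for all large $j$.*

(c) *If distinct records $v_i$ converge to $v$, then $\operatorname{cell}_0(v_i)\ne\operatorname{cell}_0(v)$ for all large $i$.*

*Proof.* (a) Suppose that the heights are bounded above, and let $x_k$ be a highest vertex. By Lemma 6, each $x_i$ equals $gx_k$ for some $g$ that is affine on $\operatorname{cell}_0(x_k)$. Choose $n$ such that this cell contains $x_k(n)$, and hence all later coordinates. Then $x_i$ is determined by $x_i|_{n+1}$. Compactness leaves only finitely many possibilities, a contradiction.

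So there are infinitely many records. The first two formulas are immediate. The third follows from (4), since $u_{j+1}\succeq_0u_j$ and their heights differ by at most $E$.

(b) Take a ray in $L$ starting at $y$. By (a), it has a first vertex $u$ with $h(x,u)\ge0$. Concatenating paths gives $x\succeq_Ru$, so $d(x,u)\le\rho(R)$.

For the last assertion, fix an $S$-path from $x_0$ to some $y\in L$. Its heights are bounded, so $u_j\succeq_0y$ for large $j$.

(c) Choose $n$ with $v(n)\in\operatorname{cell}_0(v)$. For large $i$ we have $v_i(n)=v(n)$. Suppose that $\operatorname{cell}_0(v_i)=\operatorname{cell}_0(v)$. Then this cell contains both $v_i(n)$ and $\theta(v_i)$. Applying Lemma 6 to the path from $v_i$ back to $x_0$ gives
$$0<\theta(x_0)-x_0(n)\le\lambda^{-h(x_0,v_i)}.$$
This is impossible for large $i$. ∎

### 5.2. A forest

Let $\mathcal G$ be the graph on $\mathcal X$ that joins distinct points $x,y$ when $d(x,y)\le D$. Paths may repeat a vertex consecutively.

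**Lemma 8.** *Every closed path in $\mathcal G$ is null-homotopic once all triangles of $\mathcal G$ are filled.*

*Proof.* An edge is homotopic to an $S$-path of length at most $D$, since the vertices of that path are pairwise at distance at most $D$. So it suffices to consider a closed $S$-path.

View it as a cyclic list. Delete its entries one at a time, in order of non-decreasing height, until at most two remain. We maintain the property that consecutive surviving entries differ in height by at most $E$.

Suppose that $v$ is deleted, and let $u,w$ be its surviving neighbours. Their heights above $v$ lie in $[0,E]$, so the property persists. All entries deleted earlier are no higher than $v$. Applying (4) with $R=E$ along the original path shows that $u,v,w$ are pairwise at distance at most $D$. Hence the deletion is a homotopy. ∎

The *oscillation* of a function on a set is its supremum minus its infimum there.

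**Lemma 9.** *There are a live set $L$, an integer $n$, and a function $f:\mathcal X\to\mathbb Z$ depending only on $x|_n$, such that $|f(x)-f(y)|\le d(x,y)$ and $f$ has oscillation greater than $3D$ on every live subset of $GL$.*

*Proof.* For each truncation $v=y|_n$ with $y\in\mathcal X$, put
$$f_v(x)=\min\{r:x|_n\in S^rv\}.$$
By (R1), these functions are finite-valued and form a countable family $f_1,f_2,\dots$. Each is $1$-Lipschitz for $d$.

Suppose that the lemma fails. Starting from any live set $L_0$, we can choose live sets $L_i\subseteq GL_{i-1}$ such that $f_i$ has oscillation at most $3D$ on $L_i$.

By Lemma 7(b), the late records of a ray in $L_k$ lie in $S^DL_i$ for every $i\le k$. By compactness, there is a point $y\in\bigcap_iS^DL_i$. Take a ray from $y$ in the live set $S^DL_0$, with records $u_j$.

The set $S^D\{u_0,u_1,\dots\}$ is infinite, $S$-connected and contained in a compact set. For each $i$, all but finitely many of its points lie in $S^{2D}L_i$, again by Lemma 7(b). A ray in it therefore has a live accumulation set
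$$\Omega\subseteq\bigcap_iS^{2D}L_i.$$
Every $f_i$ has oscillation at most $7D$ on $\Omega$. Fixing $x\in\Omega$ and using the functions $f_{x|_n}$, we see that $\Omega$ has at most $|S^{7D}|$ truncations of each length. So $\Omega$ is finite, a contradiction. ∎

Fix these $L,n,f$, and colour $\mathcal X$ by $\chi=\lfloor f/D\rfloor$. Write $x\sim y$ if a monochromatic $\mathcal G$-path joins $x$ to $y$. Let $\mathcal T$ be the simple graph whose vertices are the $\sim$-classes, two distinct classes being adjacent when a $\mathcal G$-edge joins them.

**The graph $\mathcal T$ is a forest.** Indeed, the colours of adjacent vertices differ by at most $1$. So each triangle of $\mathcal G$ has two vertices in the same class, and maps to an edge or vertex of $\mathcal T$. Since classes are connected, a cycle in $\mathcal T$ would lift to a closed path in $\mathcal G$. By Lemma 8, that cycle would be null-homotopic in the graph $\mathcal T$, which is impossible.

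**Lemma 10.** *Let $K\subseteq GL$ be live. There is a set $M=S^mK$ with the following properties.*

(a) *Any two equivalent points of $K$ are joined by a monochromatic $\mathcal G$-path in $M$.*

(b) *The graph of monochromatic $\mathcal G$-edges in $M$ has finite components.*

*In particular, $\sim$ is a stable relation on $K$.*

*Proof.* Put $R=DE$. Call a monochromatic $\mathcal G$-path $u=w_0,\dots,w_r=u'$ a *step* if
$$u\in S^{\rho(R)}K,\qquad h(u,w_i)\le0\ \text{ for all }i,\qquad h(u,u')\ge-R.$$
Write $w_i=t_iw_{i-1}$ with $t_i\in S^D$. The *type* of the step, with this choice of the $t_i$, consists of $u|_n$, the interval $\operatorname{cell}_R(u)$, and the restriction of $t_r\cdots t_1$ to that interval.

Expanding the $t_i$ into generators gives an $S$-path of height at most $R$ above $u$. By Lemma 6 and the compactness of $S^{\rho(R)}K$, there are only finitely many types.

For each type that occurs, fix one step of that type and its sequence $(t_i)$. Apply this sequence to the initial vertex of any other step of the same type. The resulting path is monochromatic, because its colours depend only on the initial truncation $u|_n$. By (R2), it has the same final vertex as the given step. Hence there is $m$ such that the endpoints of every step are joined monochromatically in $M=S^mK$.

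Now take a monochromatic path between two points of $K$, and cut it at a highest vertex. By symmetry, it suffices to treat the part from an endpoint $x\in K$ to that vertex. Mark each vertex that is at least as high as all earlier ones. The first and last vertices are marked.

Each marked vertex $u$ satisfies $u\succeq_Rx$, so it lies in $S^{\rho(R)}K$ by Lemma 7(b). A $\mathcal G$-edge changes height by at most $R$, so consecutive marked vertices differ in height by at most $R$. The portion between them, read backwards, is therefore a step. This proves (a).

Suppose that a component $X$ in (b) is infinite. Then $S^DX$ is an infinite $S$-connected subset of the compact set $S^DM\subseteq GL$, and $f$ has oscillation at most $3D$ on it. The accumulation set of a ray in $S^DX$ contradicts Lemma 9. This proves (b).

Stability now follows from (3), Lemma 5(a), and restriction from $M$ to $K$. ∎

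### 5.3. The contradiction

For $x,y\in L$, write $x\approx y$ if there are $x',y'\in L$ with
$$x\sim x',\qquad y'\in Sx',\qquad y'\sim y.$$
This relation is symmetric, and it is stable as a composite of stable relations. The set $L$ is $\approx$-live. Choose a minimal $\approx$-live set $Z\subseteq L$, and a geodesic ray $z_0,z_1,\dots$ in the graph $(Z,\approx)$. By Lemma 5(b) and minimality,
$$\text{every point of }Z\text{ is an accumulation point of }(z_i). \tag{5}$$

Let $C_i$ be the $\sim$-class of $z_i$. These classes are distinct: if $z_i\sim z_j$ with $i<j$, then $z_i\approx z_{j+1}$, although the ray is geodesic. Thus $(C_i)$ is a ray in the forest $\mathcal T$.

**Each $C_i$ contains a record.** Take $M$ from Lemma 10 applied to $L$, and put $K=S^DM$. Join $z_i$ to $z_{i+1}$ by a $\mathcal G$-path in $M\cap(C_i\cup C_{i+1})$. Replace each edge by an $S$-path of length at most $D$, and concatenate. We obtain an $S$-path in $K$ to which Lemma 7 applies.

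Its records form a $\mathcal G$-path starting in $C_0$. For any given $i$, each sufficiently late record lies in a class equal or adjacent to some $C_j$ with $j>i$. Since $\mathcal T$ is a forest, the path of records must visit $C_i$. We can therefore choose distinct records
$$v_i\in C_i\cap K.$$

**The classes are uniformly bounded over an open subset of $Z$.** Apply Lemma 10 to $K$, obtaining a compact set $M'$. Let $\mathcal M\subseteq M'\times M'$ be the closed relation (3) with $r=D$.

For a finite set $U\subseteq G$ containing $1$, let $Z_U$ consist of the points $z\in Z$ such that, for all $t\in U$ and $s\in S^D$,
$$(tz,stz)\notin\mathcal M\qquad\text{or}\qquad stz\in Uz.$$
The first alternative is an open condition on $z$, and the second is closed. Hence $Z_U$ is a countable union of closed sets.

The countably many sets $Z_U$ cover $Z$: given $z$, choose $U$ so that $Uz$ is its finite $\mathcal M$-component. By Baire's theorem, some $Z_U$ contains a non-empty relatively open set $V\subseteq Z$. For $z\in V$, the set $Uz$ contains the $\mathcal M$-component of $z$. Lemma 10(a) thus gives
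$$z\in V,\quad v\in K,\quad v\sim z\quad\Longrightarrow\quad v\in Uz. \tag{6}$$

**Conclusion.** The function $\theta$ is lower semicontinuous, being a supremum of continuous functions. For each $t\in U$, the function $z\mapsto\lceil Q\theta(tz)\rceil$ is therefore lower semicontinuous and takes finitely many values. It attains its maximum over $V$ on a non-empty open subset. After shrinking $V$ finitely many times, we may assume that $\operatorname{cell}_0(tz)$ is independent of $z\in V$, for each $t\in U$.

Choose $z\in V$. By (5) and (6), there are a fixed $t\in U$ and a subsequence along which
$$z_i\in V,\qquad z_i\to z,\qquad v_i=tz_i.$$
Along it, $v_i\to tz$ and $\operatorname{cell}_0(v_i)=\operatorname{cell}_0(tz)$. This contradicts Lemma 7(c).

Proposition 2, and with it Theorem A, is proved. ∎

## 6. Proof of Theorem B

We use three further results.

* Thompson's group $F$ is non-amenable [14]; see also [10, 9].
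* A group of orientation-preserving circle homeomorphisms with no non-abelian free subgroup preserves a probability measure (Margulis [12]). This is needed only for $G[\Gamma]$.
* A non-uniform lattice $\Gamma$ preserves a locally finite tessellation of the hyperbolic plane by finite-sided ideal polygons. For $\mathrm{PSL}_2(\mathbb Z)$, take the Farey tessellation. In general, take the Epstein–Penner decomposition [7] for a torsion-free normal subgroup of finite index, using a $\Gamma$-invariant family of horoballs.

We first conjugate $G[\Gamma]$ to a piecewise linear group, following the classical construction of Minkowski and Thurston for the modular group.

Each edge of the tessellation cuts $\mathbb P^1$ into two arcs. The adjacent polygon on either side subdivides the corresponding arc into $k\ge2$ arcs of the same kind. Fix a base edge, and match its two arcs with $[0,\frac12]$ and $[\frac12,1]$. Whenever an arc has been matched with an interval, match its $k$ subarcs, in order, with consecutive subintervals of relative lengths
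$$2^{-1},2^{-2},\dots,2^{-(k-1)},2^{-(k-1)}.$$

By local finiteness, every vertex is reached. The vertices are dense, since otherwise one polygon would contain a half-plane. The dyadic subdivision points are also dense. So the matching extends to a homeomorphism $\phi:\mathbb P^1\to\mathbb R/\mathbb Z$.

Given $\gamma\in\Gamma$, subdivide finitely many times until the $\gamma$-preimages of the endpoints of the base edge are subdivision points. Then $\gamma$ carries each arc of this partition onto a matched arc, respecting all further subdivisions. Hence $\phi\gamma\phi^{-1}$ has finitely many pieces, each of the form
$$t\longmapsto2^et+c,\qquad e\in\mathbb Z,\quad c\in\mathbb Z[1/2].$$
The same is then true of every element of $\phi G[\Gamma]\phi^{-1}$. Its breakpoints are rational, since two distinct maps of this form can agree only at a rational point. We identify $G[\Gamma]$ with this conjugate.

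Suppose that $K\le G[\Gamma]$ fixes a point and is not elementary amenable. Choose a finitely generated subgroup $K_0$ that is not elementary amenable. If the fixed point is irrational, every generator is the identity near it. So in all cases $K_0$ fixes a rational point. Cutting the circle there embeds $K_0$ in $P_2$, and Theorem A gives a copy of $F$. This proves $2\Rightarrow3$ for $H[\Gamma]$.

Now suppose that $K\le G[\Gamma]$ is not elementary amenable and has no non-abelian free subgroup. By Margulis's theorem, it preserves a probability measure $\mu$. The rotation number is then a homomorphism $K\to\mathbb R/\mathbb Z$, and its kernel is not elementary amenable. Each element of the kernel has a fixed point, so its orbitals are $\mu$-null and it fixes $\operatorname{supp}\mu$ pointwise. The preceding paragraph gives a copy of $F$ in the kernel. This proves $2\Rightarrow3$ for $G[\Gamma]$.

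Finally, $3\Rightarrow1$ because $F$ and non-abelian free groups are non-amenable, and $1\Rightarrow2$ because elementary amenable groups are amenable. ∎

## References

1. C. Bleak, M. G. Brin, J. T. Moore, *Complexity among the finitely generated subgroups of Thompson's group*, J. Comb. Algebra 5 (2021); arXiv:1711.10998.
2. C. Bleak, T. Brough, S. Hermiller, *Determining solubility for finitely generated groups of PL homeomorphisms*, Trans. Amer. Math. Soc. 374 (2021).
3. C. Bodart, D. D'Angeli, D. Perego, E. Rodaro, *A graph-theoretical characterisation of subgroups of Thompson's group V*, arXiv:2608.02111.
4. M. G. Brin, *The ubiquity of Thompson's group F in groups of piecewise linear homeomorphisms of the unit interval*, J. London Math. Soc. 60 (1999); arXiv:math/9705205, Theorem 1.
5. M. G. Brin, *Elementary amenable subgroups of R. Thompson's group F*, Internat. J. Algebra Comput. 15 (2005).
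6. M. G. Brin, C. C. Squier, *Groups of piecewise linear homeomorphisms of the real line*, Invent. Math. 79 (1985).
7. D. B. A. Epstein, R. C. Penner, *Euclidean decompositions of noncompact hyperbolic manifolds*, J. Differential Geom. 27 (1988).
8. J. Hyde, R. Skipper, M. C. B. Zaremsky, *Action graphs, semiconjugacy, and non-embedding in Thompson's group V*, arXiv:2605.20564.
9. K. Juschenko, *A note on non-amenability of Thompson's group F*, arXiv:2612.04474.
10. S. Kim, Y. Lodha, *A note on the proof of nonamenability of F*, arXiv:2610.18360.
11. Y. Lodha, J. T. Moore, *A nonamenable finitely presented group of piecewise projective homeomorphisms*, Groups Geom. Dyn. 10 (2016).
12. G. Margulis, *Free subgroups of the homeomorphism group of the circle*, C. R. Acad. Sci. Paris Sér. I Math. 331 (2000).
13. N. Monod, *Groups of piecewise projective homeomorphisms*, Proc. Natl. Acad. Sci. USA 110 (2013); arXiv:1209.5229.
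14. OpenAI, *Thompson's group F is nonamenable*, preprint, September 2026, github.com/openai/math.
15. M. V. Sapir, *Some group theory problems*, Internat. J. Algebra Comput. 17 (2007); arXiv:0704.2899.
16. B. Stankov, *Non-triviality of the Poisson boundary of random walks on the group H(ℤ) of Monod*, Ergodic Theory Dynam. Systems 41 (2021).
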